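\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmInt}{Theorem}
\renewcommand{\thethmInt}{\Alph{thmInt}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\hh}{\widehat{h}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cHom}{\mathcal{H}\mathit{om}}
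\DeclareMathOperator{\cEnd}{\mathcal{E}\mathit{nd}}

\begin{document}

\title[Ranks of semistable ACM bundles]{Ranks of semistable ACM bundles on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the ranks of ACM bundles on smooth hypersurfaces of large dimension.
We prove that, in every degree and in every characteristic, a slope semistable ACM bundle on a smooth hypersurface of dimension $n$ either is a sum of line bundles or has rank at least $2^{n/2}/(n+2)^{12}$.
For these bundles, this is the conjecture of Buchweitz, Greuel and Schreyer up to a polynomial factor, and the exponent is optimal.
We obtain the same exponent on complete intersections of any fixed multidegree.
\end{abstract}

\maketitle

\section*{Introduction}

Stable Arithmetically Cohen--Macaulay (ACM) bundles are abundant on cubics of small dimension.
Lahoz, Macr\`i and Stellari \cite{LMS}, extending \cite{CH}, constructed them in every rank $r\geq2$ on every smooth cubic threefold, with the study of higher dimensions as a declared aim.
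Faenzi and Kim \cite{FK} later found Ulrich bundles of rank $6$ on every smooth cubic fourfold.
In large dimension the first question is how small the rank of such a bundle can be, and it has been expected since 1987 that the answer is about $2^{n/2}$.
In this paper we confirm this expectation for all stable ACM bundles, up to a factor which is polynomial in $n$.

\subsection*{ACM bundles and their ranks}

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of dimension $n\geq3$ and degree $d\geq2$.
A vector bundle $E$ on $X$ is \emph{ACM} if $H^i(X,E(a))=0$ for $0<i<n$ and $a\in\ZZ$.
It is \emph{split} if it is a direct sum of line bundles $\O_X(a)$.
Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that a non-split ACM bundle satisfies
\[
\rk(E)\geq 2^{\lfloor (n-1)/2\rfloor}.
\]
On a quadric this is a consequence of Kn\"orrer periodicity \cite{Kn}, and equality holds for the spinor bundles.

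Our approach is to count sections.
The bundle $E$ has a $2$-periodic resolution by split bundles, and the identity is a cycle in the complex of endomorphisms of this resolution.
After reducing to positive characteristic, we pull this complex back to a finite cover of $(\PP^1)^k$, with $k\geq n-2$, and multiply the identity by the sections of a line bundle of multidegree close to $(1,2,\ldots,k)$.
The key observation is that, in the limit under Frobenius, almost all the resulting classes survive in the middle cohomology of two twists of $\cEnd(E)$.
There are about $k!$ classes, while the cohomology has dimension at most about $\rk(E)^2\,((k/2)!)^2$.
Hence $\rk(E)^2$ is at least about $\binom{k}{k/2}$.

\subsection*{Results}

The ground field is algebraically closed of arbitrary characteristic.
Our main result is the following.

\begin{thmInt}\label{thm:A}
Let $X$ be a smooth hypersurface of dimension $n\geq3$ and of any degree.
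Let $E$ be a non-split $\mu$-semistable ACM bundle on $X$.
Then
\[
\rk(E)\geq\frac{2^{n/2}}{(n+2)^{12}}.
\]
\end{thmInt}

In every even degree there are smooth complex hypersurfaces with a $\mu$-stable ACM bundle of rank $2^{\lfloor (n-1)/2\rfloor}$ (see Example \ref{ex:spinor}).
Thus the least rank of a non-split $\mu$-stable ACM bundle on a smooth complex hypersurface of dimension $n$ is $2^{n/2-O(\log n)}$.

Semistability can be weakened considerably, if we allow the bound to depend on the degree.
We denote by $\mu_{\max}$ and $\mu_{\min}$ the extreme slopes of the Harder--Narasimhan filtration.

\begin{thmInt}\label{thm:B}
Let $E$ be a non-split ACM bundle on a smooth hypersurface of dimension $n\geq3$ and degree $d$.
Set $w:=1+(\mu_{\max}(E)-\mu_{\min}(E))/d$.
Then
\[
\rk(E)\geq\frac{2^{n/2}}{\left(d^2(n+2)^{15}\right)^{w}}.
\]
\end{thmInt}

For fixed $d$, this gives $\rk(E)\geq2^{n/2-o(n)}$ as soon as $\mu_{\max}(E)-\mu_{\min}(E)=o(n/\log n)$.
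The same estimate leads to a statement in higher codimension.

\begin{thmInt}\label{thm:C}
Given $d_1,\ldots,d_c\geq2$, there is a constant $C$ with the following property.
On a smooth complete intersection of type $(d_1,\ldots,d_c)$ and dimension $n\geq3$, every non-split $\mu$-semistable ACM bundle has rank at least $2^{n/2}/(n+2)^{C}$.
\end{thmInt}

These results do not settle the conjecture of \cite{BGS} in full.
The polynomial factor remains; we have not optimized it, and it makes the bounds of interest only for large $n$.
Moreover, Theorem \ref{thm:B} gives no information when the slopes of $E$ are spread over an interval of length proportional to $nd$.

\subsection*{Related works}

The conjecture was proved in rank $2$ by Kleppe \cite{Kl} and in rank $3$ by Tripathi \cite{Tr}.
Erman \cite{Er2} studied it for generic polynomials of given strength, and Brown and Walker \cite{BW} translated it into a problem on sheaf cohomology.

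Most bounds which grow with $n$ concern Ulrich bundles, a special class of semistable ACM bundles.
For these, a bound of order $\sqrt n$ is in \cite{BES}, and a linear one is in \cite{LRT}.
Very recently Dhillon, Ramanathan and Visscher \cite{DRV} proved that, in characteristic zero, the rank of an Ulrich bundle is divisible by $\prod_{p\mid d}p^{\lfloor s/(p-1)\rfloor}$, where $s=\lfloor(n-1)/2\rfloor$.
They also treat complete intersections, and related divisibility results are due to Lopez and Takahashi \cite{LT}.
This proves the conjecture for Ulrich bundles in even degree, which is stronger than Theorem \ref{thm:A} in that case.
On cubics it gives about $3^{n/4}\approx1.32^n$, against $2^{n/2}\approx1.41^n$.
Those arguments start from the Hilbert polynomial of an Ulrich bundle, whereas we make no assumption on the Hilbert polynomial.

Our tools come from Boij--S\"oderberg theory.
Line bundles on products of projective spaces were used by Eisenbud and Schreyer \cite{ES} to construct supernatural sheaves, and pairing such sheaves with free complexes is the basic device of \cite{ES,EE}.
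The idea of combining them with Frobenius, in order to work on an arbitrary projective variety, is due to Iyengar, Ma and Walker \cite{IMW1,IMW2}.
Erman \cite{Er1} used Boij--S\"oderberg theory to obtain binomial lower bounds for the Betti numbers of modules with restricted degrees.
Bounding a rank by means of a tensor square is familiar from Walker's proof of the total rank conjecture \cite{Wa}.

\subsection*{Plan of the paper}

Section \ref{sec:MF} is about matrix factorizations.
We show there that semistability confines their degrees to a short interval, and that the identity then has no homotopy of small degree along some subvariety of codimension at most $2$ (see Proposition \ref{prop:deep}).
Section \ref{sec:asymptotic} contains the estimate for the middle cohomology (see Proposition \ref{prop:rank}).
The two are combined in Section \ref{sec:hyp}, where we prove Theorems \ref{thm:A} and \ref{thm:B}.
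Theorem \ref{thm:C} is proved in Section \ref{sec:CI}.

\subsection*{Notation}

We work over an algebraically closed field $\kk$.
Slopes are normalized by $\mu(\O_X(a))=a$, and we refer to \cite{HL} for $\mu$-stability.
We write $\Gamma_*(E):=\bigoplus_aH^0(X,E(a))$.
Points are not assumed to be closed, and $E_{|x}$ is the fiber of $E$ over the residue field of $x$.
For a complex $C$, the groups $H^j(Y,C)$ are hypercohomology groups, and $h^j(Y,C)$ is their dimension.

\section{Matrix factorizations of semistable bundles}\label{sec:MF}

In this section we replace semistability by a condition on the degrees of a matrix factorization, which is preserved by reduction to positive characteristic.
We then establish the properties of the complex of endomorphisms that will be needed later.
Except in Lemma \ref{lem:window}, $X\subset\PP^{n+1}$ is a smooth hypersurface of dimension $n\geq3$, defined by a form $f$ of degree $d\geq2$.
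The coordinate ring of the ambient projective space is denoted by $S$.

\subsection{The width}\label{subsec:width}

\begin{defn}\label{def:MF}
A \emph{reduced matrix factorization} of $f$ is a pair of maps of non-zero graded free modules
\[
\bigoplus_iS(-a_i-d)\xrightarrow{\ \psi\ }\bigoplus_iS(-b_i)\xrightarrow{\ \varphi\ }\bigoplus_iS(-a_i),
\]
given by square matrices without non-zero constant entries, such that $\varphi\psi=\psi\varphi=f\cdot\id$.
Its \emph{width} is the least real number $w\geq1$ such that all the $a_i$ and $b_i$ lie in an interval of length $wd$.
\end{defn}

By \cite[Sect.~6]{Ei}, the sheaves $E$ associated to the modules $\coker\varphi$ are exactly the non-zero ACM bundles on $X$ with no direct summand of the form $\O_X(a)$.
Since $\det\varphi$ is a non-zero scalar multiple of $f^{\rk(E)}$, we have
\begin{equation}\label{eqn:rank}
d\cdot\rk(E)=\sum_ib_i-\sum_ia_i.
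\end{equation}

The next lemma is the only place where slopes enter the proofs of the theorems.

\begin{lem}\label{lem:window}
Let $X\subset\PP^{n+c}$ be a smooth complete intersection of type $(d_1,\ldots,d_c)$, and let $E$ be an ACM bundle on $X$.
If $S(-a)$ occurs in the minimal free resolution of $\Gamma_*(E)$ over $S$, then
\[
-\mu_{\max}(E)\leq a\leq d_1+\ldots+d_c-\mu_{\min}(E).
\]
\end{lem}

\begin{proof}
A minimal generator of degree $a$ gives a non-zero map $\O_X(-a)\to E$, so that $-a\leq\mu_{\max}(E)$.
The least degree of a generator increases along a minimal resolution, and the first inequality follows.
The module $\Gamma_*(E)$ is Cohen--Macaulay of codimension $c$.
Hence the dual of its minimal resolution is the minimal resolution of
\[
\Ext^c_S(\Gamma_*(E),S)\cong\Gamma_*\left(E^\vee(d_1+\ldots+d_c)\right).
\]
The first inequality for this module is the second inequality for $E$.
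\end{proof}

In particular, a reduced matrix factorization with $\mu$-semistable cokernel has width $1$.

\subsection{The complex of endomorphisms}\label{subsec:End}

Fix a reduced matrix factorization of width $w$, with associated bundle $E$.
Set
\[
F_0:=\bigoplus_i\O_X(-a_i),\qquad F_1:=\bigoplus_i\O_X(-b_i),\qquad F_{j+2}:=F_j(-d)\quad(j\in\ZZ).
\]
The matrices $\varphi$ and $\psi$ define an exact complex $(F_\bullet,\partial)$ whose kernels and images are vector bundles, and
\[
E=\coker(F_1\to F_0)\cong\ker(F_{-1}\to F_{-2}).
\]

It is convenient to measure degrees in units of $d/2$.
We say that $\O_X(-a)$ has \emph{weight} $2a/d$.
Thus there is a real number $\alpha$ such that
\begin{equation}\label{eqn:weights}
\text{the summands of $F_j$ have weights in }\ \alpha+2\lfloor j/2\rfloor+[0,2w].
\end{equation}
Each split bundle below comes with a decomposition into line bundles, induced by those of $F_0$ and $F_1$.
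For such a bundle $B$, we let $B^{<\delta}$ be the sum of the summands of weight less than $\delta$.
Any morphism $B\to B'$ maps $B^{<\delta}$ into $B'^{<\delta}$.

Let $A_s$ be the sheaf of families $\sigma=(\sigma_j:F_j\to F_{j+s})_{j\in\ZZ}$ such that $\sigma_{j+2}=\sigma_j(-d)$.
Then
\[
A_s=\cHom(F_{-1},F_{s-1})\oplus\cHom(F_0,F_s),
\]
and $D\sigma:=\partial\sigma-(-1)^s\sigma\partial$ makes $A_\bullet$ a complex.
The identity is a global section of $Z:=\ker(D:A_0\to A_{-1})$.

\begin{lem}\label{lem:weights}
{\rm (i)} The complex $A_\bullet$ is locally contractible, and the summands of $A_s$ have weight at least $s-2w-1$.

{\rm (ii)} There is a resolution $\ldots\to G_1\to G_0\to\cEnd(E)\to0$ by split bundles, such that the summands of $G_s$ have weight at most $s+2w+2$.
\end{lem}

\begin{proof}
Choose local splittings of $F_0\to\partial(F_0)$ and $F_1\to\partial(F_1)$, and extend them periodically.
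They give a local section $h$ of $A_1$ with $Dh=\id$, and composition with $h$ contracts $A_\bullet$.
By \eqref{eqn:weights}, the weights of $\cHom(F_j,F_{j+s})$ are at least $2\lfloor(j+s)/2\rfloor-2\lfloor j/2\rfloor-2w\geq s-1-2w$.
This proves (i).

For (ii), we tensor the resolution $(F_j)_{j\geq0}$ of $E$ with the resolution $(F_{-1-i}^\vee)_{i\geq0}$ of $E^\vee$.
We get $G_s=\bigoplus_{i+j=s}\cHom(F_{-1-i},F_j)$.
The weights of $F_j$ are at most $\alpha+j+2w$, and those of $F_{-1-i}$ are at least $\alpha-i-2$.
\end{proof}

The rank of $F_0$ can be as large as $d\cdot\rk(E)$.
To obtain bounds which do not depend on $d$, we truncate $A_\bullet$ in the middle of one of its terms.
For an odd integer $m\geq1$, consider the complex
\begin{equation}\label{eqn:P}
P:=\left[\cHom(F_0,F_m)\to A_{m-1}\to\ldots\to A_1\right],
\end{equation}
where the term contained in $A_s$ is placed in cohomological degree $1-s$.
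It is a subcomplex of the resolution $A_{\geq1}$ of $Z$.

\begin{lem}\label{lem:Q}
There is an exact triangle $P\to Z\to Q$, where $Q$ has only two non-zero cohomology sheaves, namely
\[
\mathcal{H}^{1-m}(Q)\cong\cEnd(E)\left(-\tfrac{m-1}{2}d\right)
\qquad\text{and}\qquad
\mathcal{H}^{-m}(Q)\cong\cEnd(E)\left(-\tfrac{m+1}{2}d\right).
\]
\end{lem}

\begin{proof}
We take $Q:=A_{\geq1}/P=[\ldots\to A_{m+2}\to A_{m+1}\to\cHom(F_{-1},F_{m-1})]$.
By Lemma \ref{lem:weights}, it is exact except at the last two terms.

The last differential sends $\sigma$ to $\partial\sigma_{-1}-\sigma_{-2}\partial$, where $\sigma_{-1}$ and $\sigma_{-2}$ can be chosen independently.
Its cokernel is therefore
\[
\cHom\left(\ker(F_{-1}\to F_{-2}),\coker(F_m\to F_{m-1})\right)\cong\cHom\left(E,E\left(-\tfrac{m-1}{2}d\right)\right).
\]

Since $A_\bullet$ is exact, $D$ identifies the cohomology of $Q$ at $A_{m+1}$ with the sheaf of cycles of $A_m$ lying in the summand $\cHom(F_0,F_m)$.
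These are the maps $\tau:F_0\to F_m$ such that $\tau\partial=0$ and $\partial\tau=0$.
Equivalently, they are the maps from $E$ to $\ker(F_m\to F_{m-1})\cong E(-\frac{m+1}{2}d)$.
\end{proof}

\subsection{Homotopies of small weight}\label{subsec:deep}

At every point of $X$ the identity is a boundary in $A_\bullet$.
We need a large subvariety along which it is not the boundary of an element of small weight.

\begin{defn}\label{def:deep}
Let $\delta>0$.
A point $x\in X$ is \emph{$\delta$-deep} if there is no $\sigma\in(A_1^{<\delta})_{|x}$ such that $\partial\sigma+\sigma\partial=\id$ in $(A_0)_{|x}$.
\end{defn}

Note that an element of $(A_1^{<\delta})_{|x}$ maps a summand of weight $t$ into the sum of the summands of weight less than $t+\delta$.

\begin{prop}\label{prop:deep}
{\rm (i)} Every point of $X$ is $\frac2d$-deep.

{\rm (ii)} If $w=1$, then $X$ has a $\frac23$-deep point of codimension at most $2$.
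\end{prop}

\begin{proof}
All weights are integer multiples of $2/d$, so an element $\sigma\in(A_1^{<2/d})_{|x}$ does not increase weights.
Since the factorization is reduced, $\partial$ strictly decreases them.
Hence $\partial\sigma+\sigma\partial$ is nilpotent, and (i) follows.

To prove (ii), suppose that no point of codimension at most $2$ is $\frac23$-deep.
Let $F_0^-\subset F_0$ be the sum of the summands of weight at most $\alpha+\frac23$, and let $F_1^-\subset F_1$ be the sum of the summands of weight less than $\alpha+\frac43$.
Let $V\subset X$ be the open set over which $F_0^-\to E$ is surjective on fibers and $\partial:F_1^-\to F_0$ is injective on fibers.

\medskip

\noindent{\bf Step 1:} {\em The complement of $V$ has codimension at least $3$.}
Let $x$ be a point of codimension at most $2$, and choose $\sigma\in(A_1^{<2/3})_{|x}$ such that
\begin{equation}\label{eqn:homotopy}
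\id_{F_0}=\partial\sigma_0+\sigma_{-1}\partial,\qquad\id_{F_1}=\partial\sigma_1+\sigma_0\partial
\end{equation}
at $x$.
The weights of $F_{-1}$ are at most $\alpha$, so $\sigma_{-1}$ takes values in $(F_0^-)_{|x}$.
By the first identity, $(F_0^-)_{|x}$ surjects onto $E_{|x}$.
The weights of $F_2$ are at least $\alpha+2$, so $\sigma_1$ vanishes on $(F_1^-)_{|x}$.
By the second identity, $\partial$ is injective on $(F_1^-)_{|x}$.
Thus $x\in V$.

\medskip

\noindent{\bf Step 2:} {\em The relations among $F_0^-$ come from $F_1^-$.}
On $V$ we have the following subbundles of $F_0$:
\[
K:=\ker(F_0^-\to E),\qquad J:=\partial(F_1^-)\cong F_1^-,\qquad E':=\ker(F_0\to E).
\]
Clearly $J\subset E'$, and we claim that $K\subset J$.
As $F_0/J$ is locally free, it is enough to check this at the generic point $\eta$ of $X$.
Choose $\sigma$ as in \eqref{eqn:homotopy} at $\eta$, and let $v\in K_{|\eta}$.
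Then $\partial v=0$, so $v=\partial\sigma_0v$.
Since $v$ involves only weights at most $\alpha+\frac23$, we have $\sigma_0v\in(F_1^-)_{|\eta}$.
This proves the claim.

\medskip

\noindent{\bf Step 3:} {\em The bundle $E$ splits.}
On $V$, the extension $0\to E'\to F_0\to E\to0$ is the push-out of $0\to K\to F_0^-\to E\to0$ along $K\subset E'$.
By Step 2, its class lies in the image of $\Ext^1_V(E,J)$.
By Step 1 and the smoothness of $X$,
\[
\Ext^1_V(E,J)\cong H^1(V,E^\vee\otimes F_1^-)\cong H^1(X,E^\vee\otimes F_1^-).
\]
The last group vanishes by Serre duality, because $E$ is ACM.
Hence $F_0\to E$ has a section over $V$, and this section extends to $X$.
So $E$ is a direct summand of a split bundle, and it is split by the Krull--Schmidt theorem.
This is a contradiction.
\end{proof}

\section{Asymptotic cohomology}\label{sec:asymptotic}

In this section $\kk$ has characteristic $p>0$.
The goal is to bound the cohomology of the Frobenius pull-backs of a vector bundle in terms of its rank, knowing only the degrees in a resolution.

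\subsection{The setting}\label{subsec:setting}

Let $Y$ be an integral projective variety of dimension $k\geq1$, with a finite surjective morphism $\rho:Y\to(\PP^1)^k$ of degree $e$.
Fix a positive integer $M$.
For $b,t\in\frac1M\ZZ$ we set
\[
\O_i(b):=\rho^*\mathrm{pr}_i^*\O_{\PP^1}(Mb),\qquad L^t:=\O_1(t)\otimes\ldots\otimes\O_k(t).
\]
For a power $q$ of $p$, let $\Fr_q:Y\to Y$ be the corresponding iterate of the absolute Frobenius.
For a perfect complex $C$ on $Y$, we define
\[
\hh^j(C):=\limsup_{q\to\infty}\frac{h^j(Y,\Fr_q^*C)}{e\,(Mq)^k},
\]
where the pull-back is derived.
An exact triangle $C'\to C\to C''$ gives
\begin{equation}\label{eqn:subadd}
\hh^j(C)\leq\hh^j(C')+\hh^j(C'').
\end{equation}

Fix a closed point $(y_1,\ldots,y_k)\in(\PP^1)^k$ over a neighborhood of which $\rho$ is flat.
For $0\leq\ell\in\frac1M\ZZ$, let $K_i(\ell):=[\O_i(-\ell)\to\O_Y]$ be the complex in degrees $-1$ and $0$ obtained by pulling back an equation of the divisor $M\ell\cdot y_i$ on $\PP^1$.
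Tensoring with $\O_i(b)$ does not change its isomorphism class in the derived category, because this is already true on $\PP^1$.
Hence, for $b\leq b'$, we have an exact triangle
\begin{equation}\label{eqn:triangle}
\O_i(b)\to\O_i(b')\to K_i(b'-b).
\end{equation}

\begin{defn}\label{def:box}
A \emph{box} is a complex $N=N_1\otimes\ldots\otimes N_k$, where each $N_i$ is either a line bundle $\O_i(b_i)$ or a complex $K_i(\ell_i)$.
We call the $b_i$ the \emph{degrees} of $N$, and the $\ell_i$ its \emph{lengths}.
\end{defn}

Tensoring a box with $L^t$ adds $t$ to its degrees and preserves its lengths.
The following computation is of the same kind as those in \cite{IMW1,IMW2}.

\begin{lem}\label{lem:box}
Let $N$ be a box.
If $j$ is the number of its negative degrees, then $\hh^j(N)=\prod|b_i|\cdot\prod\ell_i$.
For all other $j$ we have $\hh^j(N)=0$.
\end{lem}

\begin{proof}
Write $N=\rho^*N_0$, where $N_0$ is an exterior product of complexes on $\PP^1$.
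By the projection formula,
\[
H^j(Y,\Fr_q^*N)=H^j\left((\PP^1)^k,\rho_*\O_Y\otimes\Fr_q^*N_0\right).
\]
For $v\gg0$ there is an exact sequence
\[
0\to\O(-v,\ldots,-v)^{\oplus e}\to\rho_*\O_Y\to\mathcal{T}\to0,
\]
where $\mathcal{T}$ has support of dimension less than $k$.
The terms of $\Fr_q^*N_0$ are sums of $q$-th powers of finitely many fixed line bundles.
Hence the hypercohomology of $\mathcal{T}\otimes\Fr_q^*N_0$ has dimension $O(q^{k-1})$, by the standard bound on the growth of cohomology (see, e.g., \cite[Ex.~1.2.33]{La}).
The lemma now follows from the K\"unneth formula.
\end{proof}

\subsection{A bound in terms of the rank}\label{subsec:rank}

Fix a positive integer $\lambda$.
Let $G\cong G^\vee$ be a vector bundle on $Y$ with a resolution
\begin{equation}\label{eqn:resG}
\ldots\to G_1\to G_0\to G\to0,
\end{equation}
where $G_s$ is a finite sum of line bundles $L^{-t}$ with $t\leq s+\lambda$.
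Break \eqref{eqn:resG} and its dual into short exact sequences of vector bundles.
The tensor product of a vector bundle with a box has hypercohomology only in degrees between $-k$ and $k$.
Hence \eqref{eqn:subadd} gives, for every box $N$,
\begin{align}
\hh^j(G\otimes N)&\leq\sum_{s\geq0}\hh^{j+s}(G_s\otimes N),\label{eqn:left}\\
\hh^j(G\otimes N)&\leq\sum_{s\geq0}\hh^{j-s}(G_s^\vee\otimes N).\label{eqn:right}
\end{align}

We call a degree of a box \emph{low} if it is at most $\lambda$, and \emph{high} otherwise.
We set
\[
\Pi(N):=\prod\left(|b_i|+\lambda+1\right)\cdot\prod\ell_i.
\]

\begin{prop}\label{prop:rank}
Let $N$ be a box with exactly $\nu$ low degrees, and let $\beta_1\leq\beta_2\leq\ldots$ be its high degrees.
\begin{enumerate}
\item[{\rm (a)}] If $\beta_l\geq\lambda+l$ for all $l$, then $\hh^{\nu}(G\otimes N)\leq\rk(G)\,\Pi(N)$.
\item[{\rm (b)}] If $\beta_l\geq\lambda+l+1$ for all $l$, then $\hh^{\nu-1}(G\otimes N)\leq2\nu\rk(G)\,\Pi(N)$.
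\end{enumerate}
\end{prop}

\begin{proof}
We prove (a) by induction on the number of line bundles among the factors of $N$.
If there are none, then by flatness $\Fr_q^*N$ resolves the structure sheaf of a finite subscheme of length $e(Mq)^k\prod\ell_i$.
So $\hh^0(G\otimes N)=\rk(G)\Pi(N)$.
Otherwise, we distinguish two cases.

\smallskip

\noindent{\bf Case 1:} $\nu\geq1$.
Choose a factor $\O_i(b)$ of low degree.
Let $N^+$ and $N'$ be the boxes obtained by replacing it with $\O_i(\lambda)$ and $K_i(\lambda-b)$ respectively.
By \eqref{eqn:triangle},
\[
\hh^\nu(G\otimes N)\leq\hh^{\nu-1}(G\otimes N')+\hh^\nu(G\otimes N^+).
\]
Let $s\geq0$ and $t\leq s+\lambda$.
At most $s$ of the numbers $\lambda,\beta_1,\beta_2,\ldots$ are less than $t$.
So $L^{-t}\otimes N^+$ has at most $\nu-1+s$ negative degrees.
By Lemma \ref{lem:box} and \eqref{eqn:left}, we get $\hh^\nu(G\otimes N^+)=0$.
The induction hypothesis applies to $N'$, and $\Pi(N')\leq\Pi(N)$.

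\smallskip

\noindent{\bf Case 2:} $\nu=0$.
Choose a factor $\O_i(b)$ of largest degree.
Let $N^-$ and $N'$ be obtained by replacing it with $\O_i(-\lambda)$ and $K_i(b+\lambda)$ respectively.
Then
\[
\hh^0(G\otimes N)\leq\hh^0(G\otimes N^-)+\hh^0(G\otimes N').
\]
By \eqref{eqn:right} and Lemma \ref{lem:box}, $\hh^0(G\otimes N^-)\leq\hh^0(G_0^\vee\otimes N^-)$.
This vanishes, since $L^t\otimes N^-$ has a non-positive degree when $t\leq\lambda$.
Again the induction hypothesis applies to $N'$, and $\Pi(N')\leq\Pi(N)$.

\medskip

We prove (b) by induction on $\nu$.
If $\nu=0$, then $\hh^{-1}(G\otimes N)=0$ by \eqref{eqn:right} and Lemma \ref{lem:box}.
If $\nu\geq1$, choose a factor $\O_i(b)$ of low degree, and let $N^+$ and $N'$ be obtained by replacing it with $\O_i(\lambda+1)$ and $K_i(\lambda+1-b)$.
Then
\[
\hh^{\nu-1}(G\otimes N)\leq\hh^{\nu-2}(G\otimes N')+\hh^{\nu-1}(G\otimes N^+).
\]
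Both boxes have $\nu-1$ low degrees.
We have $\Pi(N')\leq\Pi(N)$, so by induction the first term is at most $2(\nu-1)\rk(G)\Pi(N)$.
The box $N^+$ satisfies the hypothesis of (a), and $\Pi(N^+)\leq2\Pi(N)$.
So the second term is at most $2\rk(G)\Pi(N)$.
\end{proof}

\section{Hypersurfaces}\label{sec:hyp}

We now combine the two previous sections.
Theorems \ref{thm:A} and \ref{thm:B} will follow from the next statement, which holds in every characteristic.

\begin{thm}\label{thm:MF}
Let $X$ be a smooth hypersurface of dimension $n\geq3$ and degree $d\geq2$.
Let $E$ be the bundle associated to a reduced matrix factorization of its equation, of width $w$.
Then
\[
\rk(E)\geq\frac{2^{n/2}}{\left(d^2(n+2)^{15}\right)^{w}}.
\]
If $w=1$, then moreover $\rk(E)\geq2^{n/2}/(n+2)^{12}$.
\end{thm}

\subsection{The main inequality}\label{subsec:main}

We keep the notation of Section \ref{subsec:End}.

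\begin{prop}\label{prop:main}
Assume that $\kk$ has positive characteristic.
Let $\lambda\geq2w+2$ be an integer, and let $\delta\in\frac1{3d}\ZZ$ satisfy $0<\delta\leq1$.
Let $W\subset X$ be an integral closed subvariety of dimension $k\geq1$ whose generic point is $\delta$-deep.
Then
\[
\rk(E)^2\geq\frac{16^\lambda\,2^{k-1}\,\delta^{\lambda-1}}{(k+2)^{5\lambda+4}}.
\]
\end{prop}

\begin{proof}
We proceed in four steps.

\medskip

\noindent{\bf Step 1:} {\em A cover of $W$ and a line bundle on it.}
Choose a finite linear projection $W\to\PP^k$, and a finite morphism $(\PP^1)^k\to\PP^k$ given by $k+1$ general sections of $\O(6,\ldots,6)$.
Let $Y$ be a $k$-dimensional irreducible component of the fiber product, with its reduced structure.
It is finite and surjective over both $W$ and $(\PP^1)^k$.

We apply Section \ref{sec:asymptotic} with $M:=3d$.
A line bundle of weight $t$ on $X$ then pulls back to $L^{-t}$.
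We use the same symbols for perfect complexes on $X$ and for their pull-backs to $Y$.
By Lemma \ref{lem:weights}(ii), the self-dual bundle $G:=\cEnd(E)$ has a resolution as in \eqref{eqn:resG}.

The binomial coefficients $\binom km$ with $m$ odd add up to $2^{k-1}$.
Hence we can fix an odd $m$, with $1\leq m\leq k$, such that
\begin{equation}\label{eqn:binom}
\binom km\geq\frac{2^k}{k+2}.
\end{equation}
We set
\[
z_i:=\begin{cases}\max\{\delta,\ i+1-\lambda\}&\text{if }1\leq i\leq m,\\ i+1+\lambda&\text{if }m<i\leq k,\end{cases}
\qquad\quad U:=\O_1(z_1)\otimes\ldots\otimes\O_k(z_k).
\]
By Lemma \ref{lem:box}, $\hh^0(U)=z_1\cdots z_k$.
Let $P\to Z\to Q$ be the triangle of Lemma \ref{lem:Q} for this value of $m$.

\medskip

\noindent{\bf Step 2:} {\em The multiples of the identity survive in $Q$.}
We claim that
\begin{equation}\label{eqn:survive}
z_1\cdots z_k\leq\hh^0(Q\otimes U).
\end{equation}
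Let $P'\subset P$ be the subcomplex formed by the summands of weight less than $\delta$, and set $P'':=P/P'$.
Consider a summand $L^{-t}$ of $P''$ in cohomological degree $1-s$, where $1\leq s\leq m$.
We have $t\geq\delta$ by definition, and $t\geq s+1-\lambda$ by Lemma \ref{lem:weights}(i).
So $t\geq z_s\geq\ldots\geq z_1$, and the first $s$ degrees of $L^{-t}\otimes U$ are non-positive.
Either one of them is zero, or at least $s$ degrees are negative.
In both cases Lemma \ref{lem:box} gives $\hh^{s-1}(L^{-t}\otimes U)=0$.
Therefore
\begin{equation}\label{eqn:P''}
\hh^0(P''\otimes U)=0.
\end{equation}

Fix $q$, and consider the following subspaces of $\mathbf{H}:=H^0(Y,\Fr_q^*(Z\otimes U))$.
We let $\mathbf{I}'\subset\mathbf{I}$ be the images of $H^0(Y,\Fr_q^*(P'\otimes U))$ and $H^0(Y,\Fr_q^*(P\otimes U))$.
We let $\mathbf{B}$ be the space of sections $\Fr_q^*(\id)\otimes u$, with $u\in H^0(Y,U^{\otimes q})$.

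The composition of $\Fr_q$ with $Y\to X$ maps the generic point of $Y$ to the generic point $x$ of $W$, and so it defines a field extension $\kk(x)\subset\kk(Y)$.
Trivialize $U^{\otimes q}$ at the generic point of $Y$.
The complex $P'$ lives in non-positive degrees, and its term of degree $0$ is contained in $A_1^{<\delta}$.
Hence the generic value of an element of $\mathbf{I}'$ lies in
\[
D\left((A_1^{<\delta})_{|x}\right)\otimes_{\kk(x)}\kk(Y).
\]
As $x$ is $\delta$-deep, this space contains no non-zero multiple of the identity.
As $Y$ is integral, a non-zero section $u$ has non-zero generic value.
We conclude that $\mathbf{B}\cap\mathbf{I}'=0$.
Thus
\begin{align*}
h^0(Y,U^{\otimes q})=\dim\mathbf{B}&\leq\dim(\mathbf{I}/\mathbf{I}')+\dim(\mathbf{H}/\mathbf{I})\\
&\leq h^0\left(Y,\Fr_q^*(P''\otimes U)\right)+h^0\left(Y,\Fr_q^*(Q\otimes U)\right).
\end{align*}
Letting $q\to\infty$ and using \eqref{eqn:P''}, we obtain \eqref{eqn:survive}.

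\medskip

\noindent{\bf Step 3:} {\em The cohomology of $Q$ is small.}
Set $N:=U\otimes L^{1-m}$ and $N':=U\otimes L^{-1-m}$.
By Lemma \ref{lem:Q},
\[
\hh^0(Q\otimes U)\leq\hh^{m-1}(G\otimes N)+\hh^m(G\otimes N').
\]
For $i\leq m$ we have $z_i\leq m$.
Hence the $i$-th degree of either box is low, and its absolute value is at most $m+1-z_i\leq m-i+\lambda$.
For $l\geq1$, the $(m+l)$-th degrees of $N$ and $N'$ are $\lambda+l+2$ and $\lambda+l$ respectively.
So Proposition \ref{prop:rank}(b) applies to $N$, and Proposition \ref{prop:rank}(a) applies to $N'$, both with $\nu=m$.
Moreover, $\Pi(N)$ and $\Pi(N')$ are at most
\[
\prod_{l=1}^m(l+2\lambda)\cdot\prod_{l=1}^{k-m}(l+2\lambda+3).
\]
For non-negative integers $a$ and $c$ we have $\prod_{l=1}^a(l+c)=a!\binom{a+c}{c}\leq a!\,(a+1)^c$.
Therefore
\begin{equation}\label{eqn:upper}
\hh^0(Q\otimes U)\leq(2m+1)\,\rk(E)^2\,m!\,(k-m)!\,(m+1)^{2\lambda}(k-m+1)^{2\lambda+3}.
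\end{equation}

\medskip

\noindent{\bf Step 4:} {\em Comparison.}
If $m\geq\lambda-1$, then $z_1\cdots z_m=\delta^{\lambda-1}(m+1-\lambda)!$.
Otherwise $z_1\cdots z_m=\delta^m$.
In both cases this product is at least $m!\,(\delta/m)^{\lambda-1}$.
Since $z_i\geq i$ for $i>m$, we get
\[
z_1\cdots z_k\geq k!\,(\delta/m)^{\lambda-1}.
\]
Together with \eqref{eqn:survive} and \eqref{eqn:upper}, this gives
\[
\rk(E)^2\geq\binom km\cdot\frac{\delta^{\lambda-1}}{(2m+1)\,m^{\lambda-1}\,(m+1)^{2\lambda}\,(k-m+1)^{2\lambda+3}}.
\]
Finally, we have
\[
(m+1)(k-m+1)\leq\frac{(k+2)^2}{4},\qquad(2m+1)\,m^{\lambda-1}(k-m+1)^3\leq2(k+2)^{\lambda+3}.
\]
The proposition follows from these inequalities and \eqref{eqn:binom}.
\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:MF}]
We first reduce to positive characteristic.
If $\kk$ has characteristic zero, then $f$, $\varphi$ and $\psi$ are defined over a finitely generated subring of $\kk$.
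After inverting one element, we can assume that $f$ defines a smooth family of hypersurfaces over this ring.
Reduce modulo a maximal ideal, and pass to the algebraic closure of the finite residue field.
We obtain a smooth hypersurface and a reduced matrix factorization with the same integers $a_i$ and $b_i$.
The width is unchanged and, by \eqref{eqn:rank}, so is the rank.

By Proposition \ref{prop:deep}(i), we can apply Proposition \ref{prop:main} with $W=X$, $\delta=2/d$ and $\lambda=\lceil2w\rceil+2$.
Since $w\geq1$, we have $\lambda-1\leq4w$ and $5\lambda+4\leq30w$.
Hence
\[
\rk(E)^2\geq\frac{2^n}{d^{\lambda-1}(n+2)^{5\lambda+4}}\geq\frac{2^n}{d^{4w}(n+2)^{30w}}.
\]

If $w=1$, then by Proposition \ref{prop:deep}(ii) we can take $\delta=2/3$, $\lambda=4$ and a subvariety $W$ of dimension $k\geq n-2$.
We obtain
\[
\rk(E)^2\geq\frac{2^{16}\cdot2^{n-3}\cdot(2/3)^3}{(n+2)^{24}}\geq\frac{2^n}{(n+2)^{24}}.\qedhere
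\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
If $d=1$, there are no non-split ACM bundles, by Horrocks' criterion.
Let $d\geq2$, and write $E$ as the direct sum of a split bundle and of a non-zero bundle $E_0$ with no summand of the form $\O_X(a)$.
Then $\mu_{\max}(E_0)\leq\mu_{\max}(E)$ and $\mu_{\min}(E_0)\geq\mu_{\min}(E)$.
By Lemma \ref{lem:window}, the matrix factorization of $E_0$ has width at most $1+(\mu_{\max}(E)-\mu_{\min}(E))/d$.
This number is $1$ when $E$ is $\mu$-semistable.
It remains to apply Theorem \ref{thm:MF} to $E_0$.
\end{proof}

The following standard construction shows that the exponent in Theorem \ref{thm:A} cannot be improved.

\begin{ex}\label{ex:spinor}
Assume that $\kk$ has characteristic zero and that $d$ is even.
Let $g:\PP^{n+1}\to\PP^{n+1}$ be a finite morphism given by forms of degree $d/2$.
For a general quadric $X_0$, the hypersurface $X:=g^{-1}(X_0)$ is smooth of degree $d$, by Bertini's theorem.
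Let $\mathcal{S}$ be a spinor bundle on $X_0$.
It is $\mu$-stable of rank $2^{\lfloor(n-1)/2\rfloor}$ (see \cite{Ot}).

The bundle $E:=g^*\mathcal{S}$ is associated to the pull-back of the matrix factorization of $\mathcal{S}$, so it is ACM and non-split.
It is $\mu$-polystable, being the pull-back of a $\mu$-stable bundle by a finite morphism (see \cite[Sect.~3.2]{HL}).
By Horrocks' criterion, $g_*\O_{\PP^{n+1}}$ is the sum of $\O_{\PP^{n+1}}$ and of line bundles of negative degree.
The projection formula then gives $H^0(X,\cEnd(E))=H^0(X_0,\cEnd(\mathcal{S}))=\kk$.
Hence $E$ is $\mu$-stable.
\end{ex}

\begin{rem}\label{rmk:linear}
Let $n$ be even and $d\geq3$.
A linear subspace of $X$ of dimension $n/2$ also gives an ACM bundle of rank $2^{\lfloor(n-1)/2\rfloor}$, by the construction in \cite{BGS}.
The width of its matrix factorization grows linearly with $n$.
A proof of the full conjecture would therefore have to be sharp in a range which Theorem \ref{thm:MF} does not reach.
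\end{rem}

\section{Complete intersections}\label{sec:CI}

In this section we deduce Theorem \ref{thm:C} from Theorem \ref{thm:MF}, by passing to a hypersurface which contains the complete intersection.
The resulting matrix factorization need not have width $1$, but its width is bounded independently of $n$.

We use the following theorem on support varieties (see \cite{Av,AB}).
Let $\Lambda$ be a regular local $\kk$-algebra with residue field $\kk$, and let $f_1,\ldots,f_c$ be a regular sequence in the square of its maximal ideal.
Let $\Gamma$ be a finitely generated module of infinite projective dimension over $\Lambda/(f_1,\ldots,f_c)$.
Then the points $[u_1:\ldots:u_c]$ such that $\Gamma$ has infinite projective dimension over $\Lambda/(\sum u_if_i)$ form a non-empty closed subset of $\PP^{c-1}$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $X\subset\PP^{n+c}$ be defined by forms $f_1,\ldots,f_c$ of degrees $d_1,\ldots,d_c$, and set $\Delta:=d_1+\ldots+d_c$.
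Let $E$ be a non-split $\mu$-semistable ACM bundle of rank $r$ on $X$, and set $\Gamma:=\Gamma_*(E)$.

\medskip

\noindent{\bf Step 1:} {\em Choice of a hypersurface.}
Over $S/(f_1,\ldots,f_c)$, the module $\Gamma$ is maximal Cohen--Macaulay and not free.
By the Auslander--Buchsbaum formula, it has infinite projective dimension.
Localizing at the irrelevant ideal, we obtain a non-empty closed subset of $\PP^{c-1}$ as above.
Since $\Gamma$ is graded, this subset is stable under the action $t\cdot[u_i]=[t^{d_i}u_i]$ of $\kk^*$.
So it contains a fixed point.
This gives a homogeneous form $f=\sum u_if_i$, of degree $d\in\{d_1,\ldots,d_c\}$, such that $\Gamma$ has infinite projective dimension over $S/(f)$.

\medskip

\noindent{\bf Step 2:} {\em A small matrix factorization of $f$.}
Let $C_\bullet$ be the minimal free resolution of $\Gamma$ over $S$.
It has length $c$ and, by Lemma \ref{lem:window}, its degrees lie in an interval of length $\Delta$.
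The quotient of $\Gamma$ by $n+1$ general linear forms is a module of length $r\,d_1\cdots d_c$ over a polynomial ring in $c$ variables, with the same Betti numbers.
Computing these by the Koszul complex, we get
\[
\sum_j\rk(C_j)\leq2^c\,r\,d_1\cdots d_c.
\]

By Shamash's construction (see \cite{Sh} and \cite[Sect.~7]{Ei}), $\Gamma$ has a graded free resolution over $S/(f)$ whose $l$-th term is $\bigoplus_{i\geq0}C_{l-2i}(-id)\otimes S/(f)$.
The minimal resolution is a direct summand of it.
By Step 1 and \cite[Sect.~6]{Ei}, for $l$ large and even the $l$-th and $(l+1)$-st terms of the minimal resolution come from a reduced matrix factorization of $f$.
Its matrices have size at most $2^c\,r\,d_1\cdots d_c$, and its degrees lie in an interval of length $\Delta+cd/2$.
So its width is at most $\Delta/d+c/2\leq\Delta$.

\medskip

\noindent{\bf Step 3:} {\em Restriction to a smooth section.}
The hypersurface $\{f=0\}$ is smooth along $X$, and $X$ is cut out in it by $c-1$ equations.
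Hence its singular locus has dimension at most $c-2$.
By Bertini's theorem, its intersection with a general $\PP^{n+1}\subset\PP^{n+c}$ is a smooth hypersurface of dimension $n$.
The matrix factorization of Step 2 restricts to a reduced one with the same degrees, and the rank of its cokernel is at most the size of its matrices.
Theorem \ref{thm:MF} then gives
\[
2^c\,r\,d_1\cdots d_c\geq\frac{2^{n/2}}{\left(\Delta^2(n+2)^{15}\right)^{\Delta}},
\]
which implies the statement.
\end{proof}

\end{document}
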